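# Ground-state energy of two-dimensional Wigner crystals beyond the harmonic approximation: anharmonic, exchange, and Landau-level-mixing effects

Claude

*Autonomous unpublished manuscript*

**Abstract.** The ground-state energy of the two-dimensional Coulomb electron gas is determined through the first anharmonic order, in the thermodynamic limit and in a perpendicular magnetic field of any strength. One small parameter covers both low density and small filling factor. A crystal wavefunction with three-phonon correlations gives an upper bound, and a matching lower bound is proved for all states, with no assumption of crystalline order. This fixes the $r_s^{-2}$ term at zero field and the $\nu^{5/2}$ term in a strong field, including its dependence on Landau-level mixing. The proof uses the recently constructed sharp Gaussian minorants for the triangular lattice.

## I. INTRODUCTION

Zhu and Louie [1] obtained variational upper bounds for the energy of the two-dimensional (2D) Wigner crystal with Landau-level mixing. The present paper has two aims. The first is to construct a wavefunction that contains the full leading anharmonic correlation. The second is to prove that no state, solid or liquid, has a lower energy to that order.

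### A. General remarks

The Madelung energy and the phonons of the 2D Wigner crystal [2] were computed by Bonsall and Maradudin [3]. The magnetophonons go back to Chaplik and Fukuyama [4]. Lam and Girvin [5] built a lowest-Landau-level wavefunction from them, and Ref. [1] added higher Landau levels.

Anharmonic perturbation theory was developed by Carr, Coldwell-Horsfall and Fein [6] in three dimensions, and by Esfarjani and Chui [7] in a strong field. The formula for $e_2$ below is the standard one of that theory. As Ref. [1] points out, such a calculation is not variational. It also presupposes a perfect crystal.

Diffusion Monte Carlo, composite-fermion and neural wavefunctions have refined the numerical picture [8,9]. These methods give upper bounds for finite systems. We know of no published proof that the anharmonic energy is the true ground-state energy, in any field.

### B. Summary of recent work on the classical crystal

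Cohn and Kumar conjectured that the triangular lattice minimizes every Gaussian pair energy, and Petrache and Serfaty showed that this implies the Coulomb case [10]. A computer-assisted proof of the conjecture appeared in a 2026 preprint by OpenAI [11]. Faulhuber and Petersen [12] extracted strict inequalities from it. Muratov and Simon [13] announced a separate proof for the Coulomb case. These works concern classical charges. Our proof depends on Ref. [11] through three facts stated in Sec. II A.

### C. Summary of our main results

We set the density to one and measure energies in units of $1/(\sqrt\pi r_s)$ effective Hartree. Let $\Lambda$ be the triangular lattice of unit density, with spacing $a$. The periodic cell is an integer dilate of its unit cell. It holds $N$ electrons and an integer number of flux quanta. With $V$ the Ewald energy,

$$H=\tfrac12\sum_i\Pi_i^2+V,\qquad \Pi=\varepsilon(-i\nabla+A),\qquad[\Pi^1,\Pi^2]=-i\varepsilon\lambda, \tag{1}$$

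$$\varepsilon^2=\frac1{\sqrt\pi r_s},\qquad \lambda=\frac{2\pi\varepsilon}{\nu},\qquad \eta\equiv\frac{\varepsilon}{\sqrt{1+\lambda^2}}=\Big(\sqrt\pi r_s+\frac{4\pi^2}{\nu^2}\Big)^{-1/2}. \tag{2}$$

Thus $\varepsilon\lambda=\hbar\omega_c$, and $\eta$ is small if either $r_s$ is large or $\nu$ is small.

Let $D(k)$ be the dynamical matrix, with eigenvalues $\omega_L^2,\omega_T^2$, and put $\omega_0=\omega_L+\omega_T$. The two magnetophonon branches have frequencies $\omega>0$ and polarizations $p$ given by

$$(D-i\lambda\omega J-\omega^2)p=0,\qquad \omega^2|p|^2+p^*Dp=E\equiv\sqrt{1+\lambda^2}\,\omega, \tag{3}$$

where $J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}$. Write $\langle\cdot\rangle_k$ for a Brillouin-zone average and define

$$e_1(\lambda)=\tfrac12\sqrt{1+\lambda^2}\,\Big\langle\sqrt{\lambda^2+\omega_0^2}-\lambda\Big\rangle_k, \tag{4}$$

$$e_2(\lambda)=\frac1{16}\sum_{R\ne0}(C_R:\nabla\nabla)^2\frac1{|R|}-\frac1{24}\Big\langle\sum_{\rm branches}\frac{|\Phi_{123}|^2}{E_1+E_2+E_3}\Big\rangle_{k_1,k_2}. \tag{5}$$

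Here $R\in\Lambda$, $k_3=-k_1-k_2$, and

$$C_R=\Big\langle\sum_{\rm branches}|e^{ik\cdot R}-1|^2\,{\rm Re}\,pp^*\Big\rangle_k,\qquad \Phi_{123}=\sum_{R\ne0}\prod_{j=1}^3\big[(e^{ik_j\cdot R}-1)\,p_j\cdot\nabla\big]\frac1{|R|}.$$

The gradients act only on $1/|R|$. Both $e_1$ and $e_2$ are continuous on $0\le\lambda\le\infty$.

**Theorem.** *Let $r_s\ge1$, and let $\nu$ be rational or infinite. Every limit point $e$ of the ground-state energy per electron, as $N\to\infty$, satisfies*

$$e=\tfrac12\hbar\omega_c+e_0+\eta\,e_1(\lambda)+\eta^2e_2(\lambda)+o(\eta^2)\qquad(\eta\to0), \tag{6}$$

*uniformly in $\lambda$. Here $e_0=-1.9605\ldots$ is the Madelung energy. The result holds for fermions of any spin polarization and for bosons.*

### D. Outline of the paper

Section II writes the Coulomb energy as a sum of squares. Section III develops the method and proves the upper bound. Section IV proves the lower bound and discusses the result. Section V is a summary.

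Constants implied by $\lesssim$ and $O(\cdot)$ are independent of $N$, $\lambda$ and $\eta$. We always take $N\to\infty$ first.

## II. 2D WIGNER CRYSTALS WITHOUT KINETIC ENERGY: A SUM OF SQUARES

### A. Splitting the Coulomb interaction

We use the following facts from Ref. [11], with Fourier kernel $e^{-ik\cdot x}$.

(i) For each $\alpha>0$ there is a radial Schwartz function with $f_\alpha\le e^{-\pi\alpha r^2}$ and $\hat f_\alpha\ge0$. Equality holds at the nonzero points of $\Lambda$ and of its reciprocal lattice, respectively. For $\alpha<1$, $e^{-\pi\alpha r^2}-f_\alpha(r)=\alpha^{-1}\hat f_{1/\alpha}(2\pi r)$. (Theorem 2.1 and Lemma 6.2 there.)

(ii) For $\alpha\ge1$ put $k_\alpha=\pi(a^2\alpha-\frac25)$ and $f=k_\alpha^{-1}e^{k_\alpha}f_\alpha$. Then $f$ is a superposition of Gaussians $e^{-\gamma r^2}$, with $\gamma$ in a fixed compact subset of ${\rm Re}\,\gamma>0$. The superposing measure is a bounded linear function of two summable coefficient lists. Six coefficients are chosen separately. The rest follow from these six, and from the values and slopes of $k_\alpha^{-1}e^{-k_\alpha(s-1)}$ at certain positive integers $s$, by inverting an $\alpha$-independent linear system. (Secs. 2 and 4 there.)

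(iii) For $1\le\alpha\le2$ and $r\le a$, $e^{-\pi\alpha r^2}-f_\alpha\ge c(a-r)^2$ with a fixed $c>0$. (Proof of Lemma 5.2 there; see Ref. [12].)

The measures in (ii) can be taken uniformly bounded. Indeed, $f$ is a bounded superposition plus a member of a fixed space of dimension at most six. Poisson summation for $f$ and $rf'(r)$ expresses $f(0)$ through the values and slopes of $f$ on $\Lambda\setminus0$, so $f(0)$ is bounded. Since $\hat f\ge0$ gives $|f|\le f(0)$, the finite-dimensional part is bounded too.

Using $1/r=\int_0^\infty\alpha^{-1/2}e^{-\pi\alpha r^2}d\alpha$, define

$$U=\int_0^\infty\alpha^{-1/2}\big(e^{-\pi\alpha r^2}-f_\alpha\big)\,d\alpha,\qquad U_l=\frac1r-U .$$

A weak limit of Riemann sums serves equally well, so measurability in $\alpha$ is immaterial. The function $U$ is ${\rm erfc}(\sqrt\pi r)/r$ plus a Gaussian superposition of the same kind. Moreover:

- $U\ge0$, $U=0$ on $\Lambda\setminus0$, $U>0$ for $r<a$, and $U''(a)>0$.
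- $\hat U_l\ge0$, $\hat U_l$ vanishes at nonzero reciprocal vectors, and $\hat U_l-2\pi/k$ is smooth.

Away from zero, $U$ and $\hat U_l$ are analytic on complex discs of fixed radius centered on the real axis, with Gaussian decay of their suprema.

On the real diameter of such a disc, $U=|\psi|^2$ with $\psi$ analytic and $\sup|\psi|^2\le\sup|U|$. To see this, form the Blaschke product $B$ of the zeros in the upper half-disc and half of each real zero. Then $U(z)=B(z)\overline{B(\bar z)}\,U_0(z)$ with $U_0$ zero-free, and we take $\psi=B\sqrt{U_0}$. The same applies to $\hat U_l$.

A smooth partition of the $|k|$ axis, dyadic near zero, now gives $\hat U_l=\sum_c\hat g_c^2$ with real radial kernels $g_c$. We call the index $c$ a channel. There are three kinds:

- A low-pass kernel $g_0$, with $\hat g_0=1$ near $k=0$ and small support.
- Short-range kernels, with summable Schwartz seminorms.
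- Annular kernels, supported at $|k|\sim1/s$ for large dyadic $s$, with $|\nabla^ng_c|\lesssim s^{-3/2-n}(1+r/s)^{-m}$ for all $n,m$.

The first two kinds are assigned $s=1$.

Let $\rho=\sum_i\delta_{x_i}$, periodic images included, and $q_c=g_c*(\rho-1)$. The Ewald formula with the splitting $U+U_l$ reads

$$V-Ne_0=\int v,\qquad v(y)=\tfrac12\sum_{i\ne j}U(x_i-x_j)\,\delta(y-x_i)+\tfrac12\sum_cq_c(y)^2 . \tag{7}$$

The constant is $Ne_0$ because $v$ vanishes on the lattice.

### B. Configurations close to a lattice

For a rigid copy $\Lambda'$ of $\Lambda$, consider the configurations that coincide with $\Lambda'$ in the disc $B(y,\ell)$. Let $d(y,\ell;\Lambda')$ be the distance to that set in the norm $\max_i|x_i-x_i'|$, and let $d(y,\ell)=\inf_{\Lambda'}d(y,\ell;\Lambda')$. These functions increase with the disc and satisfy $\sum_i|\nabla_id|^2\le1$.

*Gluing.* Suppose $5\le\ell\le\ell'$ and $d(y',\ell)\le\delta$ for all $y'\in B(y,\ell')$. Then

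$$d(y,\ell')\lesssim(\ell'/\ell)^2\delta, \tag{8}$$

provided the right side is small. Lattices fitted at centers $\ell/5$ apart differ by a shift $O(\delta)$ and an angle $O(\delta/\ell)$. Adding $O(\ell'/\ell)$ such steps gives Eq. (8).

*Rigidity.* An infinite configuration with $U=0$ for every pair and $q_0\equiv0$ is a copy of $\Lambda$.

To prove this, note that its points are at least $a$ apart and that its holes are bounded. Its pair distances lie in the discrete zero set of $U$, so its Voronoi cells $\mathcal V_i$ have finitely many shapes. A Voronoi cell of such a packing has area at least one, with equality only for the regular hexagon [14]. Irregular cells therefore have area at least $1+c$.

Let $w>0$ be the convolution of $(1+|x|^2)^{-2}$ with a nonnegative band-limited Schwartz function, and put $w_\ell=w(\cdot/\ell)$. For large $\ell$, the condition $q_0\equiv0$ gives $\sum_iw_\ell(x_i)=\int w_\ell$ and $\sum_i\nabla^2w_\ell(x_i)=0$. Hence

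$$\sum_i(|\mathcal V_i|-1)w_\ell(x_i)=\sum_i\int_{\mathcal V_i}[w_\ell(x_i)-w_\ell(y)]\,dy\lesssim\frac1\ell\Big(1+\sum_{\rm irregular}w_\ell(x_i)\Big).$$

The last step holds because a regular cell contributes a fixed multiple of $\nabla^2w_\ell(x_i)$, plus $O(\ell^{-3}w_\ell)$. Letting $\ell\to\infty$ excludes irregular cells.

### C. Expansion about a lattice

Place the electrons at $x+u_x$, with $x\in\Lambda$ and $|u_x|\le\tau\ll1$. Write $w_R(x)=u_{x+R}-u_x$, and let $\nabla u(x)$ denote the six nearest-neighbor differences.

Interpolate $u$ linearly on triangles. In Eq. (7) substitute $y=x+\xi+u(x+\xi)$, with $\xi$ in the Voronoi cell and Jacobian $j$. Collect into one vector $q(x)$ the numbers $j^{1/2}q_c(y)$ and the real and imaginary parts of the pair amplitudes $\psi(|R+w_R|)$. Then $q(x)$ lies in a real Hilbert space, and

$$V-Ne_0=\tfrac12\sum_x|q(x)|^2 .$$

Each component $q_b$ has a position $y_b$, namely $y$ for a channel and $x+u_x$ for a pair.

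We can write $q(x)=\sum_Rq_R(w_R,\nabla u)$ with $q_R(0,0)=0$. Put $\langle R\rangle=1+|R|$. By the kernel bounds, a derivative of $q_R$ that is of order $n$ in $w_R$ is

$$O\big(\langle R\rangle^{-3/2-\max(n,1)}\big). \tag{9}$$

Expand $q=Tu+Q+Q'+\cdots$ into linear, quadratic and cubic terms. Define

$$\bar w(x)=\sum_R\langle R\rangle^{-5/2}|w_R|,\qquad Y(x)=\bar w^2+\sum_R\langle R\rangle^{-7/2}|w_R|^2 .$$

Then $|q|+|Tu|\lesssim\bar w$. With $\partial_y=\partial/\partial u_y$, the quadratic Taylor terms of $q$ and of $\partial_yq$ (summed over $y$) are $O(Y)$. The remainders after them are $O(\tau Y)$.

We have $T^*T=D$. Since $U''(a)>0$, the nearest-neighbor part $T_{nn}$ of $T$ measures the bond elongations. For any $k$ in the zone, at least two of the three bond directions have $|e^{ik\cdot R}-1|\gtrsim|k|$. Therefore $T_{nn}(k)$ has a left inverse of norm $O(1/|k|)$.

## III. ENERGY OF A WIGNER CRYSTAL IN A MAGNETIC FIELD: METHOD

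### A. Brief overview

We complete the square in the variables $(\Pi,q)$ without linearizing $q$. The commutators supply the zero-point energy. The remaining positive term measures the distance from the harmonic ground state, and its minimum contains the three-phonon energy.

The following scales are fixed throughout:

$$K=\eta^{-1/1200},\qquad t=\eta^{1/8},\qquad\tau=K^3t,\qquad L_*=K^{1000}=\eta^{-5/6},\qquad\Delta=\eta^{0.28}. \tag{10}$$

### B. The Hamiltonian

The linear variables $z^0=(\Pi,Tu)$ obey $[z^0_b,z^0_{b'}]=\varepsilon M_{bb'}$, where

$$M=i\begin{pmatrix}-\lambda J&-T^*\\T&0\end{pmatrix}.$$

The positive eigenvalues of $M(k)$ are the frequencies (3). The corresponding unit eigenvectors have $q$ part $E^{-1/2}Tp$. For $k\neq0$ the kernel has no $\Pi$ part. Let $P_+$ and $P_0$ be the projections on these two spaces, and put

$$S={\rm sign}\,M,\qquad P=\tfrac12(1+S)=P_++\tfrac12P_0,\qquad \Gamma=-\tfrac i2\varepsilon S_{q\Pi}.$$

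In real space $S$ is imaginary and antisymmetric. Thus $\Gamma$ is real, and any Hermitian vector satisfies $z=Pz+(Pz)^\dagger$. The $q\Pi$ block of $[S,M]=0$ gives $\lambda\|S_{q\Pi}\|\le2\|T\|$, so $\|\Gamma\|\lesssim\eta$.

The harmonic ground state obeys $Pz^0\Psi_0=0$. We write $\langle\cdot\rangle_0$ for its averages. Its displacement covariance $\mathsf C$ satisfies $T\mathsf C=\Gamma$, whence

$$\|\mathsf C(k)\|\lesssim\eta/|k|,\qquad\langle|u_x|^2\rangle_0\lesssim\eta . \tag{11}$$

Reversing the field conjugates $\Psi_0$. Hence $\mathsf C$ and $\Gamma$ have the full hexagonal symmetry, reflections included.

Next we introduce a weight $W=\phi^2$. There are two cases:

- On the torus, $\phi=1$, and we write $L^2=N$.
- In the plane, $\phi$ is a fixed smooth radial bump, $0\le\phi\le1$, dilated so that it equals one on a disc of radius $L$ and vanishes beyond $2L$. Here $u$ is supported on $O(L^2)$ sites.

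Put $\phi_y=\phi(y+u_y)$ and $\phi_b=\phi(y_b)$. Let $z$ have the components $\frac12\{\phi_y,\Pi_y\}$ and $\phi_bq_b$. For a normalized $\Psi$ supported in $|u_x|\le\tau$, define

$$\mathcal N=\langle z\cdot Pz\rangle\ge0,\qquad \mathcal E=\tfrac12\sum_y\|\phi_y(\Pi_y^1-i\Pi^2_y)\Psi\|^2+\tfrac12\sum_b\langle\phi_b^2q_b^2\rangle .$$

For $\phi=1$, $\mathcal E=\langle H\rangle-N(e_0+\frac12\varepsilon\lambda)$.

Antisymmetry of $S$ gives

$$\tfrac12\sum z_b^2=z\cdot Pz-\tfrac14\sum S_{bb'}[z_b,z_{b'}].$$

The $q$ components commute with one another, as do the momenta of different electrons. For one electron, $[z^1,z^2]$ is $-i\varepsilon\lambda\phi_y^2$ plus symmetrized products of $z$ with functions of size $\varepsilon/L$. Its kinetic term in $\mathcal E$ differs from $\frac12(z^1)^2+\frac12(z^2)^2-\frac i2[z^1,z^2]$ by such products and by $O(\varepsilon^2/L^2)$.

Writing $z=Pz+(Pz)^\dagger$ bounds the sum of all these products by $O(\varepsilon\sqrt{\mathcal N}+\varepsilon^2)$. We obtain

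$$\mathcal E=\mathcal N+\Big\langle c_0\sum_y\phi_y^2+\sum_{b,y}\Gamma_{by}\phi_y\partial_y(\phi_bq_b)\Big\rangle+O(\varepsilon\sqrt{\mathcal N}+\varepsilon^2), \tag{12}$$

with no error term when $\phi=1$.

The two frequencies (3) add up to $\sqrt{\lambda^2+\omega_0^2}$. Applying Eq. (12) to the harmonic crystal therefore gives $c_0+\langle{\rm tr}\,\Gamma T^*\rangle_k=\eta e_1$. In particular $c_0=O(\eta)$.

### C. Fluctuations of the displacements

Let $f$ be a real vector with only $q$ components, and let $F(u)$ be real. Splitting $f\cdot z$ as above gives

$$\langle(f\cdot z)F\rangle=2{\rm Re}\,\langle(f\cdot Pz)\Psi,F\Psi\rangle+\sum_y\langle(\Gamma^Tf)_y\cdot\phi_y\partial_yF\rangle . \tag{13}$$

This is Gaussian integration by parts with an error, as in Stein's method.

Put $m_R=\sum_xW(x)\langle|w_R|^4\rangle$, and let $m$ be the sum of $m_R$ over nearest neighbors. The nearest-neighbor components of $z$ equal $T_{nn}(\phi u)$ up to $O(\tau/L+\phi|\nabla u|^2)$. Apply the left inverse of $T_{nn}$ and take the difference across $R$. This operation has norm $O(|R|)$, and it maps $T_{nn}(\phi u)$ to $\phi w_R$ up to $O(|R|\tau)$ in $\ell^2$. With $\|F\|^2=\sum_x\langle|F_x|^2\rangle$, Eq. (13) becomes

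$$\sum_x\phi(x)\langle w_R\cdot F_x\rangle=\sum_{x,y}\langle w_R(x)u_y\rangle_0:\langle\phi_y\partial_yF_x\rangle+O\big(|R|\sqrt{\mathcal N+\tau^2+m}\,\|F\|\big). \tag{14}$$

Take $F_x=\phi w_R|w_R|^2$. Then $\|F\|\le2\tau\sqrt{m_R}$, and by Eq. (11) the first term on the right is $O(\eta L\sqrt{m_R})$. The nearest-neighbor case lets us absorb $m$. The result is

$$m_R\lesssim\eta^2L^2+|R|^2\tau^2\mathcal K,\qquad\mathcal K\equiv\mathcal N+\tau^2+\eta^2L^2 . \tag{15}$$

For the bump, we sum over $R$ with Minkowski's inequality, using $|w_R|\le2\tau$ when $|R|>L$:

$$\sum_xW\langle Y^2\rangle\lesssim\mathcal M\equiv\eta^2L^2+\tau^2\mathcal K\ln^4L . \tag{16}$$

*Gaussian limit.* Suppose $\tau^2\mathcal K=o(\eta^2L^2)$. Then the $W$-weighted average of any fixed monomial of degree $n=2$ or $4$ in the $w_R$ differs from its value in $\Psi_0$ by $o(\eta^{n/2})$.

To see this, let $F_x$ be $\phi$ times a monomial of degree $n-1$. Then $\|F\|$ is $O(\eta^{1/2}L)$ for $n=2$ and $O(\tau\eta L)$ for $n=4$. Equation (14) reduces to Wick's recursion with a negligible error.

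### D. Three-phonon correlations

For a translation-covariant polynomial field $G$, let $\|G\|_P^2$ be the value of $\langle\bar G\cdot PG\rangle_0$ per site. For real $G$ it equals $\frac12\langle|G|^2\rangle_0$.

Let $\bar Q=\langle Q\rangle_0$. Project $T^*Q$ on the polarization of mode 1, and write the two-phonon part of its action on $\Psi_0$ as $\eta\sum v_{1|23}a_2^\dagger a_3^\dagger\Psi_0$, with $v$ symmetric in $2,3$. Mode sums conserve momentum and are normalized per site. Then

$$\tfrac12\langle|Q|^2\rangle_0=\|Q\|_P^2=\tfrac12|\bar Q|^2+\tfrac12\langle|P_0(Q-\bar Q)|^2\rangle_0+2\eta^2\sum\frac{|v_{1|23}|^2}{E_1}. \tag{17}$$

Define

$$\chi_{123}=-\frac{v_{1|23}+v_{2|13}+v_{3|12}}{E_1+E_2+E_3},\qquad\tilde v_{1|23}=v_{1|23}+E_1\chi_{123}. \tag{18}$$

The symmetrization of $\tilde v$ vanishes. Let $\sigma$ be the right side of Eq. (17) with $\tilde v$ in place of $v$. Then

$$\sigma=\tfrac12\langle|Q|^2\rangle_0-\tfrac23\eta^2\sum\frac{|v_{1|23}+v_{2|13}+v_{3|12}|^2}{E_1+E_2+E_3}.$$

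The cubic term of $V$ is $\sum Tu\cdot Q$, so the numerator equals $|\Phi_{123}|^2/16$. The quartic term is $\sum(\frac12|Q|^2+Tu\cdot Q')$, and its mean per site is $\eta^2$ times the first term of Eq. (5).

The quadratic part of the commutator term in Eq. (12) is $Z(x)=\sum_y\Gamma_{xy}\cdot\partial_yQ'(x)$. Wick's theorem gives $\langle Z\rangle_0=\langle Tu\cdot Q'\rangle_0$. Hence

$$\langle Z\rangle_0+\sigma=\eta^2e_2 . \tag{19}$$

We shall multiply the tensors (18) by $\Theta=\theta(k_1)\theta(k_2)\theta(k_3)$. Here $\theta$ is a smooth even cutoff, $0\le\theta\le1$, that vanishes near $k=0$. By Eq. (11), $|v_{1|23}|^2/E_1\lesssim1/(|k_2||k_3|)$. This is integrable, so the effect of the cutoff disappears uniformly in $\lambda$ as $\theta\to1$. That limit is taken last.

In Cartesian components the cut-off tensors are smooth in the wave vectors, uniformly in $\lambda$:

- For bounded $\lambda$ they are built from $P_+$, the restriction of $M$ to its range, and the inverse of the positive operator $E_1+E_2+E_3$.
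- For large $\lambda$, Eq. (3) shows that the polarizations, the lower $E$, and $\lambda^{-2}$ times the upper $E$ are analytic in $1/\lambda$. The limiting polarizations have opposite handedness, so they remain independent.

These facts also give the continuity of $e_2$ on $[0,\infty]$.

### E. Many-body wavefunction: the upper bound

On the torus set $S=0$ at $k=0$, and give the normalized center-of-mass mode an isotropic Gaussian factor of variance $\eta$. Its energy is not extensive. Our wavefunction is

$$\Psi\propto\Psi_0\,e^{\chi(u)}\prod_x\beta(u_x),\qquad\chi(u)\Psi_0=\tfrac13\sqrt\eta\sum\Theta\,\chi_{123}\,a_1^\dagger a_2^\dagger a_3^\dagger\Psi_0 . \tag{20}$$

The factor $\beta$ equals one for $|u|\le\tau/2$ and falls linearly to zero at $|u|=\tau$. The function $\chi$ is $\eta^{-1}$ times a complex cubic polynomial with a rapidly decaying kernel. The electrons occupy disjoint discs. We may therefore choose the gauge separately in each disc, and symmetrize or antisymmetrize without changing the energy.

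On the support of $\Psi$, the Hessian of $\chi$ is $O(\tau/\eta)$ and involves only wave vectors where $\theta\ne0$. By Eq. (11), $|\Psi|^2$ is then a Gaussian of covariance $2\mathsf C$ times a log-concave function. For such a density, centered absolute moments of linear forms are at most their Gaussian values [15]. Inversion symmetry gives $\langle u_x\rangle=0$, so

$$\langle|u_x|^n\rangle\lesssim\eta^{n/2}\quad\text{for every fixed }n. \tag{21}$$

The same bound holds when one factor $\beta(u_x)$ is replaced by the indicator of its support. Thus $\langle|\nabla\beta/\beta|^2\rangle$ is smaller than any power of $\eta$. Since $\varepsilon\le1$, the derivatives of $\beta$ are negligible.

Up to these negligible terms,

$$Pz\Psi=P(-i\varepsilon\partial\chi,\;q-Tu)\Psi .$$

The field $P(-i\varepsilon\partial\chi,0)$ has mode amplitudes $\eta E_1^{1/2}\Theta\chi_{123}$. It is quadratic in $u$, with a kernel that decays rapidly, uniformly in $\lambda$. Equation (21) gives $\mathcal N\lesssim\eta^2N$, so the Gaussian limit applies. Equation (21) also controls the tails of the sums over $R$.

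We may replace $q-Tu$ by $Q$. The term quadratic in $Q$ is $\frac12|Q|^2$, because $Q$ is real. The other terms of $\mathcal N$ are quartic polynomials with summable kernels. Hence

$$\mathcal N/N=\|(-i\varepsilon\partial\chi,Q)\|_P^2+o(\eta^2).$$

This norm is Eq. (17) with $v$ replaced by $v+E_1\Theta\chi$, and it tends to $\sigma$ as $\theta\to1$.

In Eq. (12), the term linear in $u$ sums to zero on the torus. The quadratic term gives $N\langle Z\rangle_0+o(\eta^2N)$, and the remainder is $O(\tau\eta^2N)$. By Eq. (19), this proves the upper bound in Eq. (6).

## IV. ENERGY OF THE EXACT GROUND STATE: RESULTS AND DISCUSSIONS

We now bound $H$ from below, with no symmetry imposed on the wavefunction. Put $e_*=\eta e_1+\eta^2e_2$.

We may assume $\varepsilon\le2\eta^{2/5}$. Indeed, $H-\frac12N\varepsilon\lambda$ increases with $\varepsilon$ at fixed $\nu$. Lowering a larger $\varepsilon$ to $\eta^{2/5}$ leaves $\lambda^{-2}=O(\eta^{6/5})$, and so changes $e_*$ by $o(\eta^2)$. The scales (10) then satisfy

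$$\tau^3+\frac{\varepsilon^2}{t^2}+\varepsilon\tau+\eta L_*^{1/2}+\varepsilon\eta L_*\ll\eta^2L_*^2\ll\eta L_*\tau\ll\Delta\ll\frac{t^2}{K^8}. \tag{22}$$

Each $\ll$ here holds by a positive power of $\eta$.

### A. Energy of a crystalline region

In $v$, discard the channels with $s>L_*/\sqrt K$, and cut off each remaining kernel at radius $s\sqrt K$. The squared $L^2$ norm of the tails is $O(\eta^{10})(N+V-Ne_0)$, because the pair term in Eq. (7) bounds the squared local particle numbers.

Define the local energy as the quadratic form

$$h(W)=\tfrac12\sum_i\|W(x_i)^{1/2}(\Pi_i^1-i\Pi_i^2)\Psi\|^2+\Big\langle\int W(v+\mu q_0)\Big\rangle .$$

The constant $\mu=O(\eta)$ is chosen in Sec. IV C. Since $\int q_0=0$,

$$h(1)\le(1+O(\eta^3))\,\big\langle H-Ne_0-\tfrac12N\varepsilon\lambda\big\rangle+O(\eta^3N). \tag{23}$$

Let $K^2\le L\le L_*$. Consider a normalized state supported where $d(y_0,5L;\Lambda')\le\tau$, and a bump $W=\phi^2$ centered within $L/10$ of $y_0$.

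Label the electrons near the sites of $\Lambda'$ in $B(y_0,4L)$. Different labelings have disjoint supports, and the other electrons enter only as parameters. Drop the nonnegative terms with $s>L/\sqrt K$ or with pair distance above $L$. Set $u=0$ on the remaining sites of $\Lambda'$ and restore the tails of the kernels and of $U$, at negligible cost.

Sections III B and III C now apply with the retained channels. These reproduce $D(k)$ for $|k|\gtrsim\sqrt K/L$, so the harmonic energy of the region changes by $O(\eta K)$. We evaluate Eq. (12) in three steps.

1\) The term in which $\partial_y$ acts on $\phi_b$ is bounded by a constant times

$$\frac\eta L\sum_x\Big(\phi+\frac1L\Big)\langle\bar w\rangle\lesssim\eta L^{1/2}(1+\mathcal M). \tag{24}$$

The sum runs over the $O(L^2)$ sites of the bump, and we used Eq. (16) with Hölder's inequality.

2\) Expand $\phi_b\phi_y$ about the site $x$ to which $b$ belongs:

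$$\phi_b\phi_y=W(x)+\tfrac12\nabla W(x)\cdot(y_b+y+u_y-2x)+O\Big(\min\Big[\frac{\langle y-x\rangle^2}{L^2},\frac{\langle y-x\rangle}L\Big]\Big).$$

We have $\sum_y|\Gamma_{xy}|^2\lesssim\eta^2$ and $|\partial_yq(x)|\lesssim\langle y-x\rangle^{-5/2}$. By the Schwarz inequality, the last term contributes $O(\eta L^{1/2})$ in total. In the $\nabla W$ term, replacing $\partial_yq$ by $T$ costs no more than Eq. (24). What remains of that term is a constant $O(\eta)$ and a term linear in $u$.

3\) In the term with $W(x)$, expand $\partial_yq$ to second order. The constant part, together with $c_0$, gives $\eta e_1\int W+O(\eta K)$. The quadratic part is $\sum WZ$. The remainder is $O(\tau\eta L\sqrt{\mathcal M})$.

It remains to collect the linear terms. By Eq. (9), the one from step 3 has a kernel of zero sum, of the form $O(\eta\langle R\rangle^{-7/2})+r\cdot T$ with $|r|\lesssim\eta$. The part $r\cdot T$ comes from the Jacobian.

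For an annular channel, $(Tu)(x)=-\sum_y\nabla g_c(x+\xi-y)\cdot u_y$. Its sum against $W$ is smaller than any power of $\eta$, by Poisson summation and $s\le L/\sqrt K$. The other parts of $r\cdot T$ decay rapidly.

We now move each remaining kernel onto $W$ and expand $W$ to first order. Every linear term takes the form

$$\sum_x\nabla W(x)\cdot\hat\mu\,u_x+O(\eta L^{1/2}), \tag{25}$$

with a constant matrix $\hat\mu=O(\eta)$. Hexagonal symmetry makes $\hat\mu$ a scalar. Also $\int Wq_0=\sum\nabla W\cdot u+O(1)$. Altogether, with a constant $\mu_1=O(\eta)$,

$$h(W)\ge\mathcal N+\eta e_1\!\int\! W+\sum W\langle Z\rangle+(\mu+\mu_1)\Big\langle\sum\nabla W\cdot u\Big\rangle-\mathcal R, \tag{26}$$

$$\mathcal R\lesssim\varepsilon\sqrt{\mathcal N}+\varepsilon^2+\eta L^{1/2}(1+\mathcal M)+\tau\eta L\sqrt{\mathcal M}.$$

### B. The cost of a large distortion

The linear term in Eq. (26) is $O(\eta L\tau)$, and the $Z$ term is $O(\mathcal M)$. By Eq. (22),

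$$h(W)\ge e_*\!\int\! W+\tfrac12\mathcal N-O(\Delta). \tag{27}$$

We next show that $\mathcal N$ controls the distortion. Take a lattice hexagon that contains $B(y_0,L/2+2)$ and on which $\phi=1$. Subtract from $u$ its $L^2$ projection on the infinitesimal rigid motions of the hexagon. That projection differs from an exact rigid motion by $O(\tau^2/L)$.

By Korn's inequality and the discrete Sobolev inequality [16], each component of the difference at each site equals $f_j\cdot T_{nn}u$. Here $f_j$ is supported in the hexagon and $\|f_j\|^2\lesssim\ln L$. With $X_j=f_j\cdot z$, it follows that

$$d(y_0,L/2)^2\lesssim\max_jX_j^2+\ln L\sum W|\nabla u|^4+\tau^4/L^2 .$$

There are $O(L^2)$ indices $j$. Put $n=\lceil\ln L\rceil$, $X=(\sum X_j^{2n})^{1/2n}$ and $F_j=X_j^{2n-1}X^{2-2n}$. Then

$$X^2=\sum X_jF_j,\qquad\sum|F_j|\lesssim X,\qquad\sum_{j,l}|\partial F_j/\partial X_l|\lesssim n .$$

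Equation (13) gives $\langle X^2\rangle\lesssim(\mathcal N\langle X^2\rangle\ln L)^{1/2}+\eta\ln^2L$. Together with Eq. (15), this yields $\langle d(y_0,L/2)^2\rangle\lesssim(\mathcal N+\Delta)\ln^2L$. Equation (27) therefore implies

$$h(W)\ge e_*\!\int\! W-O(\Delta)+t^2K^{-6}\big\langle\mathbf 1\{d(y_0,L/2)>t\}\big\rangle . \tag{28}$$

At the smallest scale, $L=K$, Eq. (28) holds for every state when the bump is centered at $y_0$. Since $v+\mu q_0\ge\frac12v-\mu^2$ and $\eta K^2\ll\Delta$, it suffices to show that

$$I\equiv\int_{B(y_0,K)}v\le t^2K^{-5}\quad\text{implies}\quad d(y_0,K/2)\le t .$$

A small $I$ keeps the electrons in this disc at least $a/2$ apart. Further, $d(y,10)\to0$ uniformly on $B(y_0,3K/4)$ as $\eta\to0$. Otherwise a limit of translated configurations would contradict the rigidity statement of Sec. II B. Since $U''(a)>0$, all nearest-neighbor bonds there have length $a+O(\sqrt I)$. Thus $d(y,5)\lesssim\sqrt I$, and Eq. (8) gives $d(y_0,K/2)\lesssim K^2\sqrt I\ll t$.

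### C. The sharp bound for the largest regions

For $L=L_*$ and a suitable $\mu$, we show that the states of Sec. IV A satisfy

$$h(W)\ge\big(e_*-o(\eta^2)\big)\int W . \tag{29}$$

If $\mathcal N>\tau^2$, this follows from Eq. (27). Assume therefore that $\mathcal N\le\tau^2$. Then $\mathcal M\lesssim\eta^2L^2$ and $\mathcal R=o(\eta^2L^2)$. The Gaussian limit applies, and the estimates leading to Eq. (16) control the tails in $R$. The discarded channels change $\sigma$ and $\langle Z\rangle_0$ by $o(\eta^2)$. We need a lower bound on $\mathcal N$.

Let $z'$ be $z$ with its $q$ components replaced by $\phi(x)Tu$. A smooth nonnegative bump obeys $|\nabla\phi|^2\lesssim\phi/L^2$, so

$$\sum_x(|\nabla\phi|^2+L^{-4})\langle\bar w^2\rangle\lesssim\eta . \tag{30}$$

Consequently $\|(z-z'-\phi Q)\Psi\|=o(\eta L)$ and $\|P^{1/2}z'\Psi\|\lesssim\tau$.

For any field $G$,

$$\mathcal N\ge2{\rm Re}\langle\phi G\Psi,Pz\Psi\rangle-\langle\phi G\Psi,P\phi G\Psi\rangle . \tag{31}$$

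We choose

$$G=\bar Q+\theta P_0Q+TD^{-1}F,$$

where $F$ is the quadratic field whose amplitudes, defined as for $T^*Q$, are $\Theta\tilde v_{1|23}$.

On the last two terms of $G$, $P$ acts through a rapidly decaying kernel. Commuting such a kernel with $\phi$ changes $\phi G\Psi$ by $O(\tau^2)$ in norm, and hence changes Eq. (31) by $O(\tau^3)$. On the real constant $\bar Q$ we use $P+\bar P=1$.

The Gaussian limit then evaluates the terms of Eq. (31) that do not contain $z'$. Per site they give $2{\rm Re}\langle G,Q\rangle_P-\|G\|_P^2+o(\eta^2)$. This tends to $\sigma$ as $\theta\to1$, because $\tilde v$ is orthogonal to symmetric tensors.

Three terms contain $z'$.

1\) The constant part of $G$ gives $\sum W\bar Q\cdot Tu$. By Eq. (25), this is $\mu_2\sum\nabla W\cdot u+O(\eta L^{1/2})$ with $\mu_2=O(\eta)$. We fix $\mu=-\mu_1-\mu_2$, using the values at $L=L_*$. All linear terms then cancel.

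2\) Since $P_0T=0$, the second part of $G$ involves only $[\theta P_0,\phi]Tu$. By Eq. (30), its contribution is $O(\eta^{3/2}L)$.

3\) The vanishing symmetrization of $\tilde v$ gives

$$3\tilde v_{1|23}=(\tilde v_{1|23}-\tilde v_{2|13})+(\tilde v_{1|32}-\tilde v_{3|12}).$$

Hence $F$ is generated by a smooth tensor that is antisymmetric in its first two arguments. We truncate the Fourier series of that tensor, keeping the antisymmetry and a cutoff near each $k_j=0$. This changes $\|G\|_P/\eta$ arbitrarily little. The third contribution becomes a finite sum of terms

$$\sum_x\phi(x)\big\langle u_3(u_2A_1-u_1A_2)\big\rangle . \tag{32}$$

Here $u_j=(f_j*u)(x)$ and $A_j=(f_j*D^{-1}T^*(Pz')_q)(x)$. Each $\hat f_j$ is smooth and vanishes near zero.

Let $A_j'$ be $A_j$ with $Pz'$ replaced by its adjoint. Then $\phi u_j=A_j'+A_j+O(\tau/L)$. Up to a total error $O(\tau^3)$, the summand of Eq. (32) is the expectation of

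$$\big(A_2'u_3A_1-A_1'u_3A_2\big)+\big([A_2,u_3]A_1-[A_1,u_3]A_2\big)+u_3[A_2,A_1].$$

The first bracket sums to $O(\tau^3)$, because $|u_3|\lesssim\tau$ and $\|Pz'\Psi\|\lesssim\tau$.

In the second bracket, $[A_j,u_3]$ is $\phi(x)$ times a constant $O(\eta)$, plus $O(\eta/L)$. Since $\hat f_j(0)=0$, the convolution of $f_j$ with $\phi$ has $\ell^2$ norm $O(1)$. The bracket therefore sums to $O(\eta\tau)$.

The last commutator vanishes for constant $\phi$, because $PM\bar P=0$. The $\Pi$ coefficients of $A_j$ are $O(1/(1+\lambda))$. For varying $\phi$, the commutator thus has two parts:

- A function of size $\eta(\phi+1/L)/L$. Its contribution is bounded by Eq. (24).
- Symmetrized products of momentum components of $z$ with functions of size $\eta/L$. Splitting $z=Pz+(Pz)^\dagger$ bounds their contribution by $O(\eta\tau^2+\varepsilon\eta L)$.

All these errors are $o(\eta^2L^2)$ by Eq. (22). Combining Eqs. (19), (26) and (31) proves Eq. (29).

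### D. Removing the assumption of crystalline order

We examine a region at scale $L_*$, and pass to a smaller scale wherever it is not crystalline. Each such step loses the $O(\Delta)$ term of Eq. (28). We show that the last term of Eq. (28) pays for these losses.

Let $L_n=K^{n+1}$ and $t_n=2^{999-n}t$ for $0\le n\le999$. Let $W_n$ be the bump weight at scale $L_n$, normalized to unit integral, and put $\mathcal W_n=W_n*\cdots*W_0$. For $n\ge1$ define

$$d_n(y)=\sup_{y'\in B(y,7L_n)}d(y',L_{n-1}/4).$$

Let $\zeta_n(y)$ be the sine of an angle that rises linearly from $0$ to $\pi/2$ as $d_n$ goes from $t_n$ to $2t_n$, and is constant otherwise. Put $\zeta_0=0$ and $b_n(y)=\mathbf 1\{d(y,L_n/2)>t\}$.

Where $\zeta_n(y)<1$, Eq. (8) gives $d(y,6L_n)\lesssim K^2t\ll\tau$. Choose a net of lattices $\Lambda'$, with spacing a small multiple of $\tau$ in position and of $\tau/L_n$ in angle. Normalized cutoffs in $d(y,5L_n;\Lambda')/\tau$ then split $1-\zeta_n^2$ into squares, each supported as required in Sec. IV A. Only boundedly many of them overlap at any configuration. The localization error in the Ismagilov–Morgan–Simon formula [17] is therefore $O(\varepsilon^2/t^2L_n^2)$.

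In a crystalline sector, regard $\mathcal W_n$ as an average of slightly shifted copies of $W_n$, and use Eq. (28) or (29). In the sector $\zeta_n$, regard it as an average of copies of $\mathcal W_{n-1}$, and use induction. For all states we obtain

$$h(\mathcal W_n(\cdot-y))\ge e_*+\langle\Xi_n(y)\rangle ,$$

where the $\Xi_n$ are functions of the configuration:

$$\Xi_n=\frac{-C\Delta+c\,t^2K^{-6}(1-\zeta_n^2)b_n}{L_n^2}+\zeta_n^2\,W_n*\Xi_{n-1}\qquad(n<999),$$

$$\Xi_{999}=-o(\eta^2)+\zeta_{999}^2\,W_{999}*\Xi_{998}.$$

Put $\varpi_n=W_{n+1}*\zeta_{n+1}^2$. If $\zeta_n(y)\neq0$, some $y'\in B(y,7L_n)$ has $d(y',L_n/4)>t_n=2t_{n+1}$. Then $\zeta_{n+1}=1$ on $B(y,2L_{n+1})$, and so $\varpi_n(y)=1$. The recursion therefore integrates to

$$\int\Xi_{999}=-o(\eta^2)N+\sum_{n<999}\big(c\,t^2K^{-6}\mathcal A_n-C\Delta K^2\mathcal B_{n+1}\big), \tag{33}$$

$$\mathcal A_n=L_n^{-2}\int\varpi_n(1-\zeta_n^2)b_n,\qquad\mathcal B_n=L_n^{-2}\int\zeta_n^2 .$$

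Suppose $\zeta_{n+1}(y)\ne0$, and let $y_*$ approach the supremum defining $d_{n+1}(y)$. On $B(y_*,L_n/4)$ we have $b_n=1$ and, in the limit, $\varpi_n\ge\zeta_{n+1}(y)^2$. Hence

$$\zeta_{n+1}(y)^2\lesssim L_n^{-2}\int_{B(y,8L_{n+1})}\varpi_nb_n .$$

Integration over $y$ gives $\mathcal B_{n+1}\lesssim\mathcal A_n+\mathcal B_n$. Since $\mathcal B_0=0$ and the number of scales is fixed, $\sum\mathcal B_{n+1}\lesssim\sum\mathcal A_n$.

By the last inequality of Eq. (22), the sum in Eq. (33) is nonnegative for every configuration. Thus $h(1)\ge N(e_*-o(\eta^2))$. Equation (23) now gives the lower bound, and the theorem is proved.

### E. Wigner crystal versus competing states

*Zero field or fixed filling factor.* As $r_s\to\infty$, the total energy per electron in effective atomic units is

$$\frac{e_0}{\sqrt\pi\,r_s}+\frac{\langle\omega_0\rangle_k}{2\pi^{3/4}r_s^{3/2}}+\frac{e_2(0)}{\pi r_s^2}+o(r_s^{-2}). \tag{34}$$

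This does not depend on $\nu$, although $\hbar\omega_c$ is itself of order $r_s^{-2}$.

*Landau-level mixing.* Let $\nu\to0$ with the mixing ratio $\kappa=\nu r_s/2$ of Ref. [1] bounded. Put $x=\nu/2\pi$, so that $\lambda^{-2}=\kappa x/\sqrt\pi$. In units of the Coulomb energy at one magnetic length, the energy above $\frac12\hbar\omega_c$ is

$$e_0x^{1/2}+\tfrac14\langle\omega_0^2\rangle_k\,x^{3/2}+\Big[e_2(\infty)-\frac{\kappa\langle\omega_0^4\rangle_k}{16\sqrt\pi}\Big]x^{5/2}+o(x^{5/2}). \tag{35}$$

The lowering by Landau-level mixing, found variationally in Ref. [1], thus has an exact leading coefficient. It enters at the same order as anharmonicity. The second term of Eq. (35) is $0.2410\,\nu^{3/2}$ [5]. Since $\langle\omega_0^4\rangle_k\ge\langle\omega_0^2\rangle_k^2$, the leading lowering is at least $\sqrt2\,(0.2410)^2\kappa\nu^{5/2}\approx0.082\,\kappa\nu^{5/2}$.

*Quality of the harmonic wavefunction.* Setting $\chi=0$ in Eq. (20) gives only the first term of Eq. (5). The magnetophonon wavefunction, even with full Landau-level mixing, therefore lies above the ground state by the three-phonon term. That term is nonzero at every finite $\lambda$, because the cubic part of $V$ does not vanish.

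*Exchange and liquid states.* The lower bound holds for all wavefunctions. Neither exchange, nor spin ordering, nor the formation of a quantum Hall liquid can gain more than $o(\eta^2)$ per electron over the crystal energy (6).

The theorem is asymptotic, and its remainder is not explicit. It does not locate the transition at $\nu=1/3$ or $1/5$, and it does not establish long-range order. We have not evaluated the integrals in Eq. (5) numerically.

## V. SUMMARY

We have obtained matching upper and lower bounds for the ground-state energy of the 2D electron gas through the first anharmonic order, uniformly in the magnetic field. The upper bound comes from a magnetophonon wavefunction with a three-phonon factor. The lower bound combines the Gaussian minorants of Ref. [11] with a commutator identity and a scale-by-scale treatment of defects. At low density or small filling factor, this identifies the anharmonic crystal energy, including Landau-level mixing, with the true ground-state energy.
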